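\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Asymptotics of minimum expansion factors]{Dehn fillings, toggles, and the asymptotics of minimum expansion factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_{g,0}$ be the minimum expansion factor of a pseudo-Anosov map on the closed surface of genus $g$. We show that $\liminf \lambda_{g,0}^g$ is an algebraic number, that it is isolated among the accumulation points, and that it is approached exactly along a finite union of arithmetic progressions. All of these data are computable. Hence McMullen's question on the convergence of $\lambda_{g,0}^g$ and Hironaka's golden ratio conjecture are each settled by a finite computation. One ingredient is the sharp inequality $\lambda(f)^{|\chi(S)|}\geq\mu^t$ for fully-punctured maps, where $\mu$ is the golden ratio and $t$ is the number of toggles in the veering triangulation.
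\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_{g,s}$ be the oriented surface of genus $g$ with $s$ punctures, where $\chi(S)<0$. An orientation-preserving pseudo-Anosov map $f:S\to S$ stretches one invariant foliation and shrinks another by its \emph{expansion factor} $\lambda(f)>1$. Its \emph{normalized expansion factor} is
$$L(S,f)=\lambda(f)^{|\chi(S)|}.$$
Write $\lambda_{g,s}$ for the least expansion factor on $S_{g,s}$, and let $\mu=\frac{1+\sqrt5}{2}$. McMullen \cite{McM00} asked whether $\lambda_{g,0}^g$ converges as $g\to\infty$. Hironaka's \emph{golden ratio conjecture} \cite{Hir10} asserts that it converges to $\mu^2$.

In this paper we treat three families $\mathcal F$ at once:
\begin{itemize}
\item all pseudo-Anosov maps;
\item those defined on closed surfaces;
\item those defined on closed surfaces and having orientable foliations.
\end{itemize}
Let $m_K$ be the least expansion factor of a map in $\mathcal F$ with $|\chi(S)|=K$. In the notation of Hironaka and Tsang \cite{HT}, this is $\lambda_K$ for the first family. For the other two it is $\lambda_{g,0}$ and $\lambda_g^+$ respectively, and $K=2g-2$ is understood to be even. Our main theorem makes no assumption on the singularities.

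\begin{thm}\label{thm:main}
For each of the three families there are a real algebraic number $L_*$, a rational number $L'>L_*$, an integer $D\geq1$, a nonempty set $R\subset\Z/D$ and a function $\nu:R\to\Z_{\geq0}$ such that the following hold for all large $K$.
\begin{enumerate}
\item If the residue of $K$ lies in $R$, then for every $\varepsilon>0$,
$$L_*\leq m_K^{\,K+\nu(K)}\leq L_*+O(K^{-2+\varepsilon}).$$
\item If the residue of $K$ does not lie in $R$, then $m_K^K>L'$.
\end{enumerate}
Moreover, the algorithm in Section \ref{sec:algorithm} halts and outputs $L_*$, $L'$, $D$, $R$ and $\nu$.
\end{thm}

Thus $\liminf m_K^K=L_*$, and $m_K^K$ converges if and only if $R$ contains every residue that $K$ can take. The golden ratio conjecture is equivalent to the equality $L_*=\mu^4$ for the second family. So both problems are reduced to a finite computation.

We have not carried out that computation, which is far too large in the form given here. In particular we do not determine $L_*$, and the golden ratio conjecture remains open.

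\subsection{Background on the asymptotic problem}

Penner \cite{Pen91} proved that $\log\lambda_{g,0}\asymp1/g$. We will use three upper bounds:
\begin{equation}\label{eq:upper}
\limsup_{g\to\infty}\lambda_{g,0}^g\leq\mu^2,\qquad
(\lambda_g^+)^g\leq2+\sqrt3,\qquad
\limsup_{s\to\infty}\lambda_{1,s}^s<5.28.
\end{equation}
The first is due to Hironaka \cite{Hir10}; see also \cite{AD10,KT13}. The second is due to Minakawa \cite{Min06} and Hironaka--Kin \cite{HK06}. The third is due to Kin, Kojima and Takasawa \cite{KKT13} and comes from the Whitehead link. It shows that $\lambda_K^K$ cannot converge to $\mu^4\approx6.854$, the value suggested in \cite[Question 1.2]{HT}. Whether $\lambda_K^K$ converges at all is covered by Theorem \ref{thm:main}.

Sharp lower bounds are known when the singularities are restricted. A map is \emph{fully-punctured} if all of its singularities are punctures. Hironaka and Tsang \cite{HT} proved that $L(S,f)\geq\mu^4$ for fully-punctured maps with at least two puncture orbits. Tsang \cite{Tsa} showed that only finitely many fully-punctured maps violate this inequality. Tsang and Zeng \cite{TZ} solved the minimum problem on punctured spheres in all but finitely many cases.

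By work of Farb, Leininger and Margalit \cite{FLM11} and of Agol \cite{Ago11}, maps with bounded $L(S,f)$ arise by Dehn filling finitely many 3-manifolds. This does not by itself make the asymptotic problem finite. Each manifold has infinitely many partial fillings, filling changes the normalization, and the genus of a filled fiber is not a linear function of its cohomology class. The closest precedent for our theorem is \cite{KKT13}, where these issues are resolved by explicit calculation for one manifold, the magic manifold.

\subsection{Refinements and special cases}

The proof of Theorem \ref{thm:main} shows which 3-manifolds can realize $L_*$. This gives a form of the golden ratio conjecture that involves no limit. Let $\overline S$ denote $S$ with its punctures filled in.

\begin{thm}\label{thm:equiv}
The golden ratio conjecture holds if and only if $L(S,f)\geq\mu^4$ for every pseudo-Anosov map of one of the following two types:
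\begin{enumerate}
\item[(a)] $S$ is closed, and $1$ is an eigenvalue of $f$ on $H_1(S;\R)$;
\item[(b)] $f$ has exactly two puncture orbits, and $1$ is not an eigenvalue of $f$ on $H_1(\overline S;\R)$.
\end{enumerate}
If such a map has $L(S,f)<\mu^4$, then the veering triangulation obtained after puncturing its singularities has at most ten toggles and at most ten cusps.
\end{thm}

Toggles are a type of tetrahedron, recalled in Section \ref{sec:veering}. The last assertion comes from the following inequality, which also makes our algorithm effective.

\begin{thm}\label{thm:toggle}
Let $f:S\to S$ be a fully-punctured pseudo-Anosov map with $q$ puncture orbits, whose veering triangulation has $t$ toggles. Then $t$ is even, $t\geq q$, and
$$L(S,f)\geq\mu^t.$$
This is sharp for every even $t\geq2$. Moreover, the period $k$ of any unstable prong satisfies $k\log\lambda(f)\geq1/L(S,f)$.
\end{thm}

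In particular $\log L(S,f)\geq0.481\,q$, which bears on \cite[Question 8.5]{HT}. The volume estimates of Kojima--McShane \cite{KM18} and Adams \cite{Ada88} give the constant $0.107$.

It is asked in \cite[Question 1.3]{HT} whether $\lambda_K$ is always attained with a bounded number of punctures. A positive answer is incompatible with the golden ratio conjecture.

\begin{cor}\label{cor:level}
If there is an $s_0$ such that, for infinitely many $K$, the value $\lambda_K$ is attained on a surface with at most $s_0$ punctures, then the golden ratio conjecture is false.
\end{cor}

\subsection{Techniques used in the proof}

A partial Dehn filling of a fibered manifold corresponds to a subspace $W$ of its cohomology. It carries a number $c(W)$, the infimum of $\log L$ over the filled fibers. We show that infinitely many subspaces with bounded $c$ must accumulate inside a larger one, of dimension at least three, which still has a cusp available for filling.

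Such a larger subspace is never optimal. Fill its cusp along a slope of height $y$ close to the optimal direction. Moving away from the optimal direction costs about $y^{-2}$, while erasing the punctures gains about $y^{-1}$. It follows that the least value of $c$ is attained and isolated. On the subspaces attaining it, the Euler characteristic of a filled fiber differs from a linear function by a periodic one.

Theorem \ref{thm:toggle} is proved by comparing the two ends of each edge of the veering triangulation. We use Gu\'eritaud's description by rectangles \cite{Gue16}, and the staircases of singular points that appear in \cite{MT17,SS24}.

\subsection{Organization of paper}

Section \ref{sec:background} collects the results we quote. Section \ref{sec:toggles} proves the inequalities of Theorem \ref{thm:toggle}. Section \ref{sec:filling} studies partial fillings, and Section \ref{sec:proof} proves Theorem \ref{thm:main}. Section \ref{sec:golden} contains the applications and examples. Section \ref{sec:questions} lists some questions.

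\section{Background}\label{sec:background}

\subsection{Pseudo-Anosov maps}

We refer to \cite{FLP79} for the basic theory. Each puncture has at least one unstable prong, and each unpunctured singularity has at least three. Let $S^\circ$ be $S$ with all singularities removed. By the Euler--Poincar\'e formula, $S^\circ$ has $2|\chi(S^\circ)|$ unstable prongs at its punctures, and $|\chi(S^\circ)|\leq3|\chi(S)|$. Hence
\begin{equation}\label{eq:cube}
L(S^\circ,f)\leq L(S,f)^3.
\end{equation}

\subsection{Veering triangulations}\label{sec:veering}

Let $f:S\to S$ be fully-punctured. Give $S$ the flat structure in which unstable leaves are horizontal and stable leaves are vertical. We work in the metric completion of the universal cover, and call the added points \emph{singular}. No horizontal or vertical segment joins two singular points. Let $G$ be the group of all lifts of all powers of $f$.

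A \emph{rectangle} is an embedded flat rectangle with horizontal and vertical sides and no singular point in its interior. An \emph{edge} is a diagonal of a rectangle whose endpoints are singular. A maximal rectangle has exactly one singular point in the interior of each side. Its left and right points span its \emph{wide edge}, and its top and bottom points span its \emph{tall edge}. Every edge is the wide edge of exactly one maximal rectangle, and the tall edge of exactly one.

By \cite{Gue16}, the $G$-orbits of maximal rectangles correspond to the tetrahedra of Agol's \emph{veering triangulation} \cite{Ago11} of the mapping torus. In particular there are finitely many. A maximal rectangle, or its tetrahedron, is a \emph{toggle} if its wide and tall edges have slopes of opposite sign.

\begin{thm}[Tsang \cite{Tsa}]\label{thm:tsang}
The veering triangulation of a fully-punctured pseudo-Anosov map has at most $\frac12L(S,f)^2$ tetrahedra.
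\end{thm}

\subsection{Fibered cones}

Let $N$ be the mapping torus of a fully-punctured pseudo-Anosov map. Put $V=H^1(N;\R)$ and $\Lambda=H^1(N;\Z)$.

\begin{thm}[Thurston \cite{Thu86}, Fried \cite{Fri82}, McMullen {\cite[Section 5]{McM00}}]\label{thm:cone}
The class of the fibration lies in an open rational polyhedral cone $C\subset V$ with the following properties.
\begin{enumerate}
\item Each primitive $a\in\Lambda\cap C$ is dual to a connected cross section $S_a$ of the suspension flow. The first return map $f_a$ is a fully-punctured pseudo-Anosov map.
\item There is an integral linear form $x$, positive on $\overline C\setminus\{0\}$, with $x(a)=|\chi(S_a)|$.
\item There is a positive real-analytic function $h$ on $C$, homogeneous of degree $-1$, with $h(a)=\log\lambda(f_a)$. It tends to infinity at the boundary of $C\cap\{x=1\}$.
\item There are integral coordinates $(v_1,\dots,v_b)$ on $V$ and a Perron--Frobenius matrix $A$, whose entries are Laurent polynomials with nonnegative integer coefficients, such that $\{h=1\}$ is the set where $e^{v_b}$ is the spectral radius of $A(e^{v_1},\dots,e^{v_{b-1}})$.
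\end{enumerate}
\end{thm}

For each cusp torus $T_i$ of $N$, let $\partial_i:V\to H^1(T_i;\R)$ be the restriction map. The number of punctures of $S_a$ at this cusp is the divisibility $n_i(a)$ of the integral class $\partial_ia$.

The unstable prongs sweep out closed orbits on $T_i$. Let $\delta_i\in H_1(T_i;\Z)$ be their sum, and put $P_i(a)=\langle\partial_ia,\delta_i\rangle$. Then $P_i(a)$ is the total number of unstable prongs of $f_a$ at this cusp. So $P_i>0$ on $C$, each of these punctures has $P_i(a)/n_i(a)$ prongs, and
\begin{equation}\label{eq:EP}
\sum_iP_i=2x.
\end{equation}

Finally, let $\omega\in H^1(N;\Z/2)$ be the obstruction to transversely orienting the stable foliation of the flow. The kernel of $H^1(N;\Z/2)\to H^1(S_a;\Z/2)$ is generated by the reduction of $a$. Hence $f_a$ has orientable foliations exactly when $\omega=0$ or $a$ reduces to $\omega$.

\section{Toggles}\label{sec:toggles}

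In this section $f:S\to S$ is fully-punctured. Write $\lambda=\lambda(f)$ and $L=L(S,f)$.

\subsection{Ends of edges}

An \emph{end} is a pair $\eta=(e,v)$, where $e$ is an edge and $v$ is one of its endpoints. An element of $G$ that exchanged the endpoints of $e$ would preserve its width, so it would be a deck transformation with a fixed point. Therefore each orbit of edges gives two orbits of ends.

Given $\eta$, choose oriented flat coordinates in which $v$ is the origin and the other endpoint has abscissa $w>0$. We call $w$ the \emph{width} of $\eta$. We say that $\eta$ \emph{belongs} to the prong given by the positive horizontal axis. It is an \emph{upper} or \emph{lower} end according to the sign of its slope.

Consider the maximal rectangle $Q$ whose wide edge is $e$. Write the abscissae of its top and bottom points, in increasing order, as $\alpha(\eta)w$ and $\beta(\eta)w$. Then $0<\alpha(\eta)<\beta(\eta)<1$. The other end $\eta'$ of $e$ has the same rectangle, viewed from the opposite side, so
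\begin{equation}\label{eq:opposite}
\beta(\eta')=1-\alpha(\eta).
\end{equation}

\begin{lemma}\label{lem:previous}
Among the ends belonging to the same prong as $\eta$ and having smaller width, the widest upper end terminates at the top point of $Q$. The widest lower end terminates at the bottom point of $Q$.
\end{lemma}
\begin{proof}
The top point $z$ and the point $v$ are opposite corners of a subrectangle of $Q$, so they span an upper end. Suppose another upper end has width strictly between the abscissa of $z$ and $w$. Its rectangle cannot contain $z$, so its endpoint lies lower than $z$. That endpoint is then in the interior of $Q$, a contradiction. Lower ends are treated in the same way.
\end{proof}

Fix a horizontal prong whose image in $S$ has period $k$. Some end belongs to it, as one sees by enlarging a small rectangle along the prong. By Lemma \ref{lem:previous}, both upper and lower ends do.

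The ends belonging to this prong have distinct widths, and we list them by increasing width. The stabilizer of the prong in $G$ is generated by an element that multiplies widths by $\lambda^k$. It preserves upper and lower ends, and it has finitely many orbits on the list.

\begin{prop}\label{prop:identity}
Summing over all $G$-orbits of ends, we have
$$2\log L=\sum_\eta-\log\bigl(1-\alpha(\eta)\bigr).$$
\end{prop}
\begin{proof}
By Lemma \ref{lem:previous}, $\beta(\eta)$ is the width of the predecessor of $\eta$ divided by the width of $\eta$. So the sum of $-\log\beta(\eta)$ over one period of the list is $k\log\lambda$. The periods of the prong orbits add up to $2|\chi(S)|$. Hence $\sum_\eta-\log\beta(\eta)=2\log L$. Now apply \eqref{eq:opposite}.
\end{proof}

\subsection{The inequalities}

Divide each list into maximal \emph{runs} of upper ends and of lower ends. By Lemma \ref{lem:previous}, an upper end begins a run exactly when the bottom point of $Q$ lies to the right of its top point. This says that the tall edge has negative slope, that is, that $Q$ is a toggle. The same holds for lower ends. So there are exactly $2t$ orbits of runs.

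Each prong orbit accounts for at least two of them, which gives $t\geq q$. Passing from the wide edge to the tall edge of a maximal rectangle permutes the orbits of edges. Along each cycle of this permutation the sign of the slope changes an even number of times. Hence $t$ is even.

On a prong of period $k$, let $y_j$ be the width of the last end in the $j$th run, and put $\ell_j=\log(y_j/y_{j-2})$. If $\eta$ begins the $j$th run, then Lemma \ref{lem:previous} gives
$$\alpha(\eta)\geq y_{j-2}/y_j=e^{-\ell_j}.$$
Each $\ell_j$ is at most $k\log\lambda$, and their sum over one period is $2k\log\lambda$. So the $2t$ numbers $\ell_j$ have total $4\log L$.

In Proposition \ref{prop:identity}, keep only the ends that begin a run. Since $-\log(1-e^{-\ell})$ is convex in $\ell$, we obtain
$$2\log L\geq\sum-\log(1-e^{-\ell_j})\geq-2t\log\bigl(1-L^{-2/t}\bigr).$$
Thus $z=L^{1/t}$ satisfies $z^{-1}\leq1-z^{-2}$, which means $z\geq\mu$.

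If instead we keep only two runs on a single prong of period $k$, we obtain
$$L^{-1}\leq1-\lambda^{-k}\leq k\log\lambda.$$
This proves Theorem \ref{thm:toggle}, apart from sharpness, which is shown in Section \ref{sec:examples}.

\section{Filling spaces}\label{sec:filling}

\subsection{Models}

Fix one of the families $\mathcal F$. By \eqref{eq:upper}, we have $m_K^K<14$ for all large $K$.

\begin{defn}
A \emph{model} is a tuple $(N,C,J,\Omega)$ of the following kind.
\begin{itemize}
\item $N$ and $C$ come from a fully-punctured pseudo-Anosov map whose veering triangulation has at most $\frac12 15^6$ tetrahedra.
\item $J$ is a set of cusps of $N$. It is arbitrary for the first family, and it consists of all cusps for the other two.
\item $\Omega=\Lambda$, unless we are in the third family and $\omega\neq0$. In that case $\Omega$ is the set of classes reducing to $\omega$.
\end{itemize}
A class $a$ is \emph{allowed} if it is primitive, lies in $C\cap\Omega$, and satisfies $P_i(a)\geq3n_i(a)$ for all $i\in J$. Put
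$$\kappa(a)=x(a)-\sum_{i\in J}n_i(a).$$
\end{defn}

There are finitely many models, and in each of them $\Omega$ is a union of cosets of $2\Lambda$.

If $a$ is allowed, then filling the punctures of $S_a$ at the cusps in $J$ gives a map in $\mathcal F$ with $|\chi|=\kappa(a)$ and expansion factor $e^{h(a)}$. Conversely, by \eqref{eq:cube} and Theorem \ref{thm:tsang}, every map in $\mathcal F$ with $L(S,f)\leq15$ arises in this way.

Let $W\subset V$ be a rational subspace meeting $C$. Each $\partial_iW$ is nonzero, since $P_i>0$ on $C$. Put
$$I(W)=\{i\in J:\dim\partial_iW=1\}.$$
For $i\in I(W)$, let $\sigma_i(W)$ be the primitive integral generator of $\partial_iW$ for which $p_i(W)=\langle\sigma_i(W),\delta_i\rangle$ is positive. Then $\partial_ia=\frac{P_i(a)}{p_i(W)}\sigma_i(W)$ for $a\in W$. So the linear form
$$x_W=x-\sum_{i\in I(W)}\frac{P_i}{p_i(W)}$$
is integral on $\Lambda\cap W$. For primitive $a\in W\cap C$ we have
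\begin{equation}\label{eq:kappa}
\kappa(a)=x_W(a)-\sum_{i\in J\setminus I(W)}n_i(a).
\end{equation}

\begin{defn}
The subspace $W$ is \emph{admissible} if it meets $\Omega\setminus2\Lambda$ and $p_i(W)\geq3$ for all $i\in I(W)$. In this case we put
$$c(W)=\min_{W\cap C}x_Wh.$$
A \emph{filling space} is an admissible subspace of dimension at least two such that
$$W=\{a\in V:\partial_ia\in\R\sigma_i(W)\text{ for all }i\in I(W)\}.$$
It is \emph{terminal} if $\dim W=2$ or $I(W)=J$.
\end{defn}

By \eqref{eq:EP}, an admissible subspace has $x_W\geq x/3$ on $C$. So the minimum exists, by Theorem \ref{thm:cone}(3). An allowed class $a$ spans an admissible line, with $c(\R a)=\kappa(a)h(a)$.

A filling space is the first cohomology of the manifold obtained by filling each cusp $i\in I(W)$ along the slope annihilated by $\sigma_i(W)$. A terminal filling space contains no other filling space.

Suppose $W'\subset W$ are rational subspaces and $W'$ is admissible. Then $I(W)\subset I(W')$, and $W$ is admissible. If in addition $\dim W\geq2$ and $W$ is cut out by conditions of the form $\partial_ia\in\R\sigma$ with $i\in J$, then $W$ is a filling space. If $p_i(W')\geq p$ for all $i\in I(W')\setminus I(W)$, then \eqref{eq:EP} gives $x_W-x_{W'}\leq2x/p\leq6x_W/p$. Therefore
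\begin{equation}\label{eq:compare}
c(W')\geq(1-6/p)\,c(W).
\end{equation}

\subsection{Limits of subspaces}

Fix a norm on each $H^1(T_i;\R)$, say the maximum norm in an integral basis. Choose $B$ such that $\|\partial_iu\|\leq Bx(u)$ for all $u\in C$ and all $i$.

\begin{lemma}\label{lem:slope}
Let $W$ be a rational subspace containing a point $u\in C$ with $x(u)h(u)\leq T$. Then for every $i\in I(W)$,
$$\|\sigma_i(W)\|\leq BTe^Tp_i(W).$$
\end{lemma}
\begin{proof}
A prong of $f_a$ at the $i$th cusp has period at most $P_i(a)$. So Theorem \ref{thm:toggle} gives $P_ih\geq e^{-xh}$ at every primitive class of $C$. By homogeneity and continuity this holds on all of $C$. Hence
$$\frac{\|\sigma_i(W)\|}{p_i(W)}=\frac{\|\partial_iu\|}{P_i(u)}\leq\frac{Bx(u)h(u)}{P_i(u)h(u)}\leq BTe^T.\qedhere$$
\end{proof}

For an admissible $W$, the lemma applies with $T=3c(W)$.

\begin{prop}\label{prop:limit}
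Let $W_1,W_2,\dots$ be distinct admissible subspaces in one model, with $c(W_k)$ bounded. After passing to a subsequence, there is a filling space $W$ that contains every $W_k$ and satisfies
$$c(W)\leq\liminf c(W_k).$$
If the $W_k$ are filling spaces, then $W$ is not terminal.
\end{prop}
\begin{proof}
Pass to a subsequence on which $I(W_k)$ is a fixed set $I'$. We may also assume that for each $i\in I'$, the vector $\sigma_i(W_k)$ is either constant or tends to infinity. Let $I$ be the set of indices where it is a constant $\sigma_i$, and put
$$W=\{a\in V:\partial_ia\in\R\sigma_i\text{ for all }i\in I\}.$$
This subspace contains all of the distinct subspaces $W_k$, so it is a filling space. For $i\in J\setminus I$, the spaces $\partial_iW_k$ together span $H^1(T_i;\R)$. Hence $I(W)=I$.

By Lemma \ref{lem:slope}, $p_i(W_k)\to\infty$ for $i\in I'\setminus I$. The inequality now follows from \eqref{eq:compare}. If the $W_k$ are filling spaces, then $W$ contains infinitely many filling spaces, so it is not terminal.
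\end{proof}

\subsection{Filling lowers the minimum}

We need an elementary sieve estimate.

\begin{lemma}\label{lem:sieve}
Let $r\geq2$ and $m\geq1$. Let $b\in\Z^r$ be divisible by no prime factor of $m$, and let $u\in\R^r$ have first coordinate $1$. For every positive integer $y\equiv b_1\pmod m$ there is a primitive $a\in\Z^r$ with
$$a\equiv b\pmod m,\qquad a_1=y,\qquad\|a-yu\|=O(y^\varepsilon)\ \text{ for every }\varepsilon>0.$$
\end{lemma}
\begin{proof}
For $j\geq3$, choose $a_j\equiv b_j$ within distance $m$ of $yu_j$. Suppose that $e$ primes divide $y$ but not $m$. Consider $H$ consecutive integers $k$. By inclusion--exclusion, at least $2^{-e}H-2^e$ of them make $b_2+mk$ coprime to these primes. So such a value $a_2=b_2+mk$ exists within distance $m(4^e+1)$ of $yu_2$. The divisor bound gives $4^e=O(y^\varepsilon)$.

A prime dividing $a$ would divide $y$. It cannot divide $m$, by the assumption on $b$. It cannot be one of the other $e$ primes, by the choice of $a_2$. So $a$ is primitive.
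\end{proof}

\begin{prop}\label{prop:descent}
If a filling space $W$ is not terminal, then it contains a filling space $W'$ with $c(W')<c(W)$.
\end{prop}
\begin{proof}
Let $u\in W\cap C$ minimize $x_Wh$, and choose $i\in J\setminus I(W)$. Then $\Gamma=\partial_i(\Lambda\cap W)$ is a lattice of rank two. Choose a basis of $\Gamma$ and rescale $u$ so that $\partial_iu$ has first coordinate $1$.

Choose $a_0\in W\cap(\Omega\setminus2\Lambda)$. If $\partial_ia_0\notin2\Gamma$, let $b=\partial_ia_0$. Otherwise let $b$ be any element of $\Gamma\setminus2\Gamma$. For infinitely many $y$, Lemma \ref{lem:sieve} gives a primitive $\gamma_y\in\Gamma$ with first coordinate $y$ such that
$$\gamma_y\equiv b\pmod{2\Gamma},\qquad\|\gamma_y-y\,\partial_iu\|=O(y^{1/4}).$$
Put $W_y=\{a\in W:\partial_ia\in\R\gamma_y\}$. These are distinct hyperplanes of $W$, of dimension at least two. Each contains a point $u_y=u+O(y^{-3/4})$, which lies in $C$ when $y$ is large.

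We check that $W_y$ is admissible for large $y$. Modulo $2\Gamma$, the vector $\partial_ia_0$ is congruent to $0$ or to $\gamma_y$. So $W_y$ contains an element of $a_0+2(\Lambda\cap W)$, which lies in $\Omega\setminus2\Lambda$.

Next, suppose $j\in I(W_y)\setminus I(W)$. Then $W_y$ is the hyperplane of $W$ defined by $\partial_ja\in\R\sigma_j(W_y)$. Hence $\sigma_j(W_y)$ takes each value for at most one $y$. The numbers $x(u_y)h(u_y)$ are bounded, so Lemma \ref{lem:slope} gives $p_j(W_y)\geq3$ for large $y$. Thus $W_y$ is a filling space.

Since $u$ is a critical point of the smooth function $x_Wh$ on $W\cap C$, we have
$$x_W(u_y)h(u_y)=c(W)+O(y^{-3/2}).$$
On the other hand, $p_i(W_y)\leq\langle\gamma_y,\delta_i\rangle=O(y)$. So there is a constant $\rho>0$ such that, for large $y$,
$$c(W_y)\leq\Bigl(x_W(u_y)-\frac{P_i(u_y)}{p_i(W_y)}\Bigr)h(u_y)\leq c(W)+O(y^{-3/2})-\frac{\rho}{y}<c(W).\qedhere$$
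\end{proof}

\begin{prop}\label{prop:gap}
Among the filling spaces of all models, $c$ attains a minimum $c_*\leq\log14$. The filling spaces attaining it are terminal and finite in number. There is a $c'>c_*$ such that no filling space has $c_*<c(W)\leq c'$.
\end{prop}
\begin{proof}
The maps realizing $m_K$ give infinitely many admissible lines with $c<\log14$. By Proposition \ref{prop:limit}, there is a filling space with $c\leq\log14$. Let $c_*$ be the infimum of $c$ over all filling spaces.

Suppose there were distinct filling spaces $W_k$ with $c(W_k)\to c_*$. We may assume that they lie in one model. Proposition \ref{prop:limit} gives a non-terminal filling space with $c\leq c_*$, and Proposition \ref{prop:descent} then gives one with $c<c_*$. This is impossible.

So only finitely many filling spaces have values in some neighborhood of $c_*$. Hence the infimum is attained and isolated. The spaces attaining it are terminal by Proposition \ref{prop:descent}.
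\end{proof}

We call the filling spaces with $c(W)=c_*$ \emph{optimal}.

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The asymptotics}\label{sec:asymptotics}

Put $L_*=e^{c_*}$. Let $L'$ be any rational number in $(L_*,15)$ such that every filling space with $c(W)\leq\log L'$ is optimal. Such numbers exist by Proposition \ref{prop:gap}.

All but finitely many allowed classes with $\kappa(a)h(a)\leq\log L'$ lie in an optimal space. Otherwise we could apply Proposition \ref{prop:limit} to infinitely many exceptions and obtain an optimal space containing some of them. Consequently:

\begin{itemize}
\item[($*$)] If $K$ is large and $m_K^K\leq L'$, then $m_K=e^{h(a)}$ for an allowed class $a$ in an optimal space, with $\kappa(a)=K$.
\end{itemize}

We now find the values of $\kappa$ on an optimal space $W$. Write $\Lambda_W=\Lambda\cap W$. For primitive $a\in\Lambda_W$, define the \emph{defect}
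$$\nu_W(a)=\sum_{i\in J\setminus I(W)}n_i(a).$$
If this sum is nonempty, then $\dim W=2$, because $W$ is terminal. In that case each map $\partial_i:\Lambda_W\to H^1(T_i;\Z)$ occurring in the sum has a nonzero determinant. Let $m$ be twice the product of the absolute values of these determinants, with $m=2$ if the sum is empty.

Multiplying $\partial_ia$ by the adjugate matrix shows that $n_i(a)$ divides $m$ when $a$ is primitive. So $n_i(a)$ is the greatest common divisor of $m$ and the coordinates of $\partial_ia$. Therefore $\nu_W(a)$ depends only on the class of $a$ modulo $m\Lambda_W$. Since $m$ is even, so does membership in $\Omega$.

Choose a basis of $\Lambda_W$ in which $x_W(a)=da_1$, where $d$ is a positive integer. Say that $K$ is \emph{represented with defect $\nu$} if there are an optimal $W$ and a primitive $b\in\Lambda_W\cap\Omega$ such that
$$\nu_W(b)=\nu,\qquad K+\nu\equiv x_W(b)\pmod{dm}.$$
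Let $D$ be a common multiple of the finitely many numbers $dm$. Let $R\subset\Z/D$ be the set of represented residues, and let $\nu(K)$ be the largest defect with which $K$ is represented.

The set $R$ is nonempty. Indeed, an optimal $W$ contains an element of $\Omega\setminus2\Lambda$. This is an odd multiple of a primitive vector, which also lies in $\Omega$.

Suppose the residue of $K$ is not in $R$. By \eqref{eq:kappa}, no allowed class in an optimal space has $\kappa(a)=K$. So ($*$) gives $m_K^K>L'$ for large $K$. This proves part (2).

Suppose the residue of $K$ is in $R$. Choose $W$ and $b$ representing it with defect $\nu(K)$. Let $u$ minimize $x_Wh$, scaled so that $u_1=1$. Apply Lemma \ref{lem:sieve} with $y=(K+\nu(K))/d$. We obtain a primitive $a\in\Lambda_W\cap\Omega$ with
$$x_W(a)=K+\nu(K),\qquad\nu_W(a)=\nu(K),\qquad a/y=u+O(K^{-1+\varepsilon/2}).$$
For large $K$ this class lies in $C$. For $i\in J\setminus I(W)$, the numbers $n_i(a)$ are bounded while $P_i(a)\to\infty$. So $a$ is allowed, and $\kappa(a)=K$. Since $u$ is a critical point of $x_Wh$,
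$$(K+\nu(K))\log m_K\leq x_W(a)h(a)=c_*+O(K^{-2+\varepsilon}).$$
This is the upper bound in part (1).

It implies that $m_K^K\leq L'$ for large $K$. By ($*$), $m_K$ is realized by an allowed class $a'$ in some optimal space $W'$, with $\kappa(a')=K$. This class represents $K$ with defect $\nu_{W'}(a')$, which is therefore at most $\nu(K)$. Hence
$$(K+\nu(K))\log m_K\geq x_{W'}(a')h(a')\geq c_*.$$
This proves part (1).

\subsection{The algorithm}\label{sec:algorithm}

\emph{Listing the models.} The triangulations that come from fully-punctured pseudo-Anosov maps are exactly the layered veering triangulations \cite{Ago11}. Those with a bounded number of tetrahedra can be listed. Indeed, the veering condition is a finite check, and being layered amounts to the existence of a positive solution to a system of linear equations \cite{LMT24}.

A layering describes the monodromy by a periodic sequence of train track splittings. From this one computes $A$, $C$ and $x$; see \cite{McM00,LMT24,Par24}. The maps $\partial_i$ and the classes $\delta_i$ and $\omega$ are read off from the same triangulation and train tracks. A constant $B$ is found by checking the extremal rays of $C$. Given these data, linear algebra decides whether a rational subspace is a filling space and whether it is terminal.

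\emph{Computing $c(W)$.} Take coordinates $w_1,\dots,w_r$ with respect to a basis of $\Lambda_W$, and put $z_j=e^{w_j}$. On $W$, the functions $e^{x_W}$ and $e^{v_1},\dots,e^{v_b}$ are Laurent monomials in $z$. By Theorem \ref{thm:cone}(4), the condition $h=1$ says that $A(e^{v_1},\dots,e^{v_{b-1}})$ has a positive eigenvector with eigenvalue $e^{v_b}$.

So $e^{c(W)}$ is the minimum of a monomial on a semialgebraic subset of $\R_{>0}^r$ defined over $\mathbb Q$. By the Tarski--Seidenberg theorem \cite{BPR06}, it is a real algebraic number that can be computed exactly. In particular $L_*$ is algebraic. Exponential coordinates were used in a similar way by Sun \cite{Sun15}, who showed that the minimizing direction itself can be transcendental.

\emph{Searching below a threshold.} Given a rational number $L'\in(1,15)$, put $T=3\log L'$. For each model we build a finite tree of filling spaces. If $V$ is not a filling space, then the model has none, and we discard it. Otherwise $V$ is the root.

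A vertex $W$ with $c(W)\leq\log L'$ is \emph{marked}, and it has no children. At any other vertex $W$, compute an integer $p$ with $(1-6/p)c(W)>\log L'$. The children of $W$ are the filling spaces of the form
$$\{a\in W:\partial_ia\in\R\sigma\},$$
where $i\in J\setminus I(W)$ and $\sigma$ is a primitive integral class of norm at most a computed upper bound for $BTe^Tp$. There are finitely many children, each of smaller dimension than $W$. So the tree is finite.

Every filling space $W'$ with $c(W')\leq\log L'$ lies in a marked vertex. To see this, suppose that $W'$ lies in an unmarked vertex $W$. By \eqref{eq:compare}, some $i\in I(W')\setminus I(W)$ has $p_i(W')<p$. Lemma \ref{lem:slope} gives $\|\sigma_i(W')\|\leq BTe^Tp$. So $W'$ lies in a child of $W$, and we can repeat the argument.

\emph{Halting.} Run this search for each rational $L'\in(1,15)$ in turn. Stop when there is at least one marked vertex, and the marked vertices of all models are terminal and have one common value of $c$, which is less than $\log L'$. By Proposition \ref{prop:gap}, these conditions hold for every $L'$ slightly larger than $L_*$. So the algorithm halts.

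A terminal space contains no other filling space. Hence, when the algorithm halts, the marked vertices are all of the filling spaces with $c\leq\log L'$. They are therefore exactly the optimal spaces, and $L'$ has the property required in Section \ref{sec:asymptotics}. Finally, $D$, $R$ and $\nu$ are found by running through the primitive vectors of each $\Lambda_W$ modulo $m$. This completes the proof of Theorem \ref{thm:main}.\qed

\section{The golden ratio conjecture and sharpness}\label{sec:golden}

\subsection{An equivalent inequality}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
Let $\mathcal F$ be the family of maps on closed surfaces. By \eqref{eq:upper} and Theorem \ref{thm:main}, the golden ratio conjecture is equivalent to $L_*\geq\mu^4$.

We first rephrase the two types in terms of the mapping torus $M$. Type (a) says that $M$ is closed and $b_1(M)\geq2$.

Suppose instead that $M$ has two cusps. In $H_1(M;\R)$, the loops around the punctures at the two cusps satisfy a linear relation with positive coefficients, given by the fiber. So they span a subspace of dimension at most one. The quotient by this subspace is the first homology of the mapping torus of $\overline S$. Also $b_1(M)\geq2$. Hence type (b) says that $b_1(M)=2$ and these loops are nonzero. Equivalently, $H^1(M;\R)$ restricts isomorphically to each cusp.

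Suppose a map of either type has $L(S,f)<\mu^4$. Puncturing its singularities gives a model, with a class $a$. The subspace $W=H^1(M;\R)$ is a filling space, and $I(W)$ is the set of newly created cusps. Since $x_W(a)=|\chi(S)|$, we get $L_*\leq L(S,f)<\mu^4$.

Conversely, suppose $L_*<\mu^4$. Let $W$ be optimal, and let $M$ be obtained by filling the cusps in $I(W)$. Then $H^1(M;\R)=W$ restricts onto the cohomology of each remaining cusp. By Poincar\'e--Lefschetz duality, its image in the cohomology of the whole boundary has dimension equal to the number of remaining cusps. So this number is not one, and it is at most $\dim W$.

Since $W$ is terminal, either $M$ is closed, or $M$ has two cusps and $b_1(M)=2$. Take a primitive class of $W$ whose direction is close to the minimizing one. Its monodromy on $M$ has type (a) or (b), and its normalized expansion factor is less than $\mu^4$.

Finally, if $L(S,f)<\mu^4$, then $L(S^\circ,f)<\mu^{12}$ by \eqref{eq:cube}. Theorem \ref{thm:toggle} gives $q\leq t\leq10$, because $t$ is even.
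\end{proof}

\subsection{The number of punctures}

\begin{proof}[Proof of Corollary \ref{cor:level}]
Let $f_K$ attain $\lambda_K$ on a surface with at most $s_0$ punctures, for infinitely many $K$. By \eqref{eq:upper}, we have $\lambda_K^K<5.28$ for large $K$. By \eqref{eq:cube} and Theorem \ref{thm:toggle}, every prong of $f_K$ has period at least $5.28^{-3}/\log\lambda_K$. This tends to infinity.

A prong at a $p$-pronged puncture has period at most $ps_0$. So for large $K$, every puncture has at least three prongs and can be filled in. The genus tends to infinity, and we obtain $\liminf\lambda_{g,0}^{2g-2}\leq5.28<\mu^4$.
\end{proof}

\subsection{Examples}\label{sec:examples}

Let $f$ be the map of $S_{1,1}$ induced by $\left[\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right]$. Its veering triangulation consists of two toggles. So $f^k$ has $2k$ toggles, and $L(S_{1,1},f^k)=\mu^{2k}$. This is the sharpness claimed in Theorem \ref{thm:toggle}.

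The periodic defect is already visible in the complement of the $(-2,3,8)$-pretzel link. For closed surfaces, this manifold gives a terminal filling space $W=V$ with $c(W)=4\log\mu$. For $k\geq2$, the fiber with $|\chi|=2k$ listed in \cite[Table 1]{HT} has six punctures when $k\equiv2,3\pmod5$, and two otherwise. These numbers are its defects. So if the golden ratio conjecture holds, then $\nu(2g-2)\geq6$ for $g\equiv0,1\pmod5$.

\section{Discussion and further questions}\label{sec:questions}

Our algorithm begins by listing every layered veering triangulation below a very large size. Theorem \ref{thm:equiv} shows that only those with at most ten toggles matter for the golden ratio conjecture.

\begin{quest}
Can the layered veering triangulations with at most ten toggles be described explicitly enough to carry out the search in Section \ref{sec:algorithm}?
\end{quest}

For residues outside $R$, Theorem \ref{thm:main} gives only a lower bound. In those classes non-terminal filling spaces might contribute, and on such spaces the numbers $n_i(a)$ are unbounded.

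\begin{quest}
Does $\lambda_{g,0}^g$ have only finitely many accumulation points?
\end{quest}

Finally, the smallest value of $c$ that we know for the family of all maps comes from the Whitehead link \cite{KKT13}. Its fibers have 1-pronged punctures, so they do not yield pseudo-Anosov maps on closed surfaces by filling.

\begin{quest}
Does $\lambda_K^K$ converge to $5.2745\ldots$, the square of the largest root of $z^4-2z^3-2z+1$?
\end{quest}

\end{document}
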